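\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\cop}{\mathrm{cop}}
\newcommand{\dw}{\mathrm{dw}}
\newcommand{\kw}{\mathrm{kw}}
\newcommand{\LL}{\mathcal{L}}

\title{Monotonicity and Elimination Orders in Digraph Searching}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent DAG-width and Kelly-width are two generalizations of tree-width to directed graphs. Each counts the cops needed to win a searching game \emph{monotonically}, that is, without ever giving ground back to the robber. It has been open since these measures were introduced whether the price of monotonicity is bounded by any function, and whether each measure is bounded in terms of the other. We settle these questions.

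We prove that if $k$ cops can catch a visible robber on a digraph, then its DAG-width is at most $23\cdot 3^{k+1}(k+1)^2$. Hence the price of monotonicity in the DAG-width game is bounded.

We also construct digraphs of DAG-width at most $10$ and arbitrarily large Kelly-width. This disproves a conjecture of Hunter and Kreutzer, and it shows that the price of monotonicity in the Kelly-width game is unbounded.
\end{abstract}

\section{Introduction}

Tree-width has many equivalent descriptions, and much of its usefulness comes from the freedom to move between them. A graph has small tree-width if and only if it has a good elimination order, if and only if few cops can catch a visible robber~\cite{ST}, if and only if few cops can catch an invisible robber who moves only when disturbed~\cite{DKT}. Behind these equivalences are \emph{monotonicity theorems}: cops who can win at all can win without letting the robber return to a vertex from which he was expelled. A monotone strategy is a decomposition of the graph, so such a theorem says that a graph without a good decomposition contains a place where the robber can hide forever.

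On digraphs, where the robber has to follow the direction of the arcs, these descriptions give rise to different parameters. Monotone strategies against a visible robber define \emph{DAG-width}, introduced by Berwanger, Dawar, Hunter and Kreutzer and by Obdr\v{z}\'alek (see~\cite{BDHKO}). Elimination orders, or equivalently monotone strategies against an invisible and inert robber, define \emph{Kelly-width}, introduced by Hunter and Kreutzer~\cite{HK}. The latter authors conjectured that the two measures are within a constant factor of each other.

Exact monotonicity fails in both games. Kreutzer and Ordyniak~\cite{KO} found digraphs on which monotone strategies need about $4/3$ times as many cops in the first game, and $7/6$ times as many in the second. They left open whether the loss is bounded by any function of the number of cops; see also~\cite{AKKRS,KK}. The closest earlier work is that of Amiri, Kaiser, Kreutzer, Rabinovich and Siebertz~\cite{AKKRS}. They showed that strategies obeying a relaxed condition, called weak monotonicity, can be made monotone at a quadratic loss, and deduced that DAG-width is at most quadratic in Kelly-width. To the best of our knowledge, both monotonicity problems and the converse inequality between the widths have remained open.

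A related point of view appears in the work of Kreutzer, Ossona de Mendez, Rabinovich and Siebertz on sparse digraphs~\cite{KORS}. There a digraph is controlled by one linear order, in which the few vertices reachable from a given vertex act as a separator for paths of length at most $r$. Letting $r$ tend to infinity yields a width parameter, directed tree-depth. Kelly-width arises in the same way when only outgoing paths are followed and each path is stopped at the first vertex that outranks its start. The problems above then ask for a converse of the principle that orders give separators. A winning strategy supplies many small separators, which need not be compatible. Can they be arranged consistently along each play, and can they be arranged into a single order? We show that the first is always possible and the second is not.

We first treat the visible robber. We prove that $k$ cops can be replaced by $2^{O(k)}$ monotone ones, with no assumption on the original strategy. The proof begins by uncrossing the strategy until the sets to which the robber is confined are nested. This use of submodularity follows the tradition of~\cite{BS,ST} and, for directed path-width,~\cite{Barat}. Nesting is not enough, because a cop who was placed to split one set may lie inside the next one, and then he cannot leave. We get rid of half of these cops at a time, in the spirit of the balanced separator argument for tree-width~\cite{Reed}. To do so we sweep through a chain of minimum separators around them. The main observation is that between two consecutive separators of the chain there is a game of the same kind with a smaller parameter. During the sweep we hold back cops that would land in a part of the digraph the robber is to keep; a related device appears in~\cite{PR}. We do not know whether the exponential loss is necessary.

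We then turn to elimination orders. We construct digraphs of DAG-width at most $10$ in which every order has a vertex with many reachable later vertices. The digraphs contain many copies of a smaller example, each attached to two nodes of a common tree. A cop strategy only has to separate the copy that contains the robber. An order has to separate all of them, and some copy is always eliminated at a time when one of its two nodes is no longer available as a separator. Together with~\cite{AKKRS}, this shows that bounded Kelly-width is strictly more restrictive than bounded DAG-width.

Apart from the known game characterizations of the two widths, all proofs are self-contained.

\section{Searching Games and Elimination Orders}\label{sec:def}

All digraphs are finite. For a digraph $H$ and $S\subseteq V(H)$, the \emph{boundary} $\partial_H S$, or just $\partial S$, is the set of vertices outside $S$ that have an in-neighbor in $S$. A set function $f$ is \emph{submodular} if $f(A\cap B)+f(A\cup B)\le f(A)+f(B)$ for all $A,B$. The function $S\mapsto|\partial S|$ is submodular, since it is the difference of the coverage function $|S\cup\partial S|$ and the modular function $|S|$. For $u\in Y\subseteq V(H)$, the \emph{reach set of $u$ in $Y$} is the set of vertices reachable from $u$ in $H[Y]$. We call these sets the \emph{reach sets of $Y$}.

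\medskip\noindent\textbf{The visible robber.}
A position of the game with $k$ cops on $G$ is a pair $(C,u)$ with $C\subseteq V(G)$, $|C|\le k$ and $u\notin C$. Initially $C=\emptyset$ and the robber chooses $u$. In each round the cops announce their next set $C'$. The robber then runs along a directed path, possibly of length zero, that avoids $C\cap C'$ and ends in a vertex $u'\notin C'$. If there is no such path, he is caught. We write $\cop(G)$ for the least number of cops that have a winning strategy. A strategy is \emph{monotone} if the reach set of $u$ in $V(G)\setminus C$ never gains a vertex during a play.

\begin{theorem}[\cite{BDHKO}]
The DAG-width $\dw(G)$ is the least number of cops that have a monotone winning strategy against the visible robber on $G$.
\end{theorem}

\noindent\textbf{Territories.}
It is convenient to describe monotone strategies without listing the positions of the cops. The state of the \emph{territory game} on $H$ is a set $R$, the \emph{territory}, which initially is $V(H)$. In a move the cops \emph{play} a set $X\subseteq V(H)$. If $R\subseteq X$, the territory becomes empty. Otherwise the robber chooses a vertex $u\in R\setminus X$, and the territory becomes the reach set of $u$ in $R\setminus X$. The \emph{cost} of the move is $|\partial R|+|X|$, where $R$ is the territory before the move. The cops \emph{force} an outcome \emph{at cost $g$} if they can reach it by finitely many moves, each of cost at most $g$. We use the following facts throughout.
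\begin{itemize}
\item[(T1)] If the move $X$ turns $R$ into $R'$, then $\partial R'\subseteq\partial R\cup(X\cap R)$.
\item[(T2)] If $R\subseteq S$, then $\partial R\subseteq S\cup\partial S$.
\item[(T3)] If $R\cap\partial S=\emptyset$ and the vertex last chosen by the robber lies in $S$, then $R\subseteq S$.
\end{itemize}
As territories only shrink, the condition $R\cap\partial S=\emptyset$ holds forever once a superset of $\partial S$ has been played. By (T1), a territory forced at cost $g$ from the start of the game satisfies $|\partial R|\le g$.

\begin{lemma}\label{lem:territory}
If the cops can force the empty territory on $G$ at cost $g$, then $\dw(G)\le g$.
\end{lemma}
\begin{proof}
The cops carry out the move $X$ at territory $R$ by announcing $\partial R\cup(X\cap R)$. By (T1) the cops on $\partial R$ are already in place, so the robber cannot leave $R$. After the round, the set of vertices he can reach is exactly the new territory.
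\end{proof}

\noindent\textbf{Elimination orders and the inert robber.}
Let $<$ be a linear order on $V(G)$. For $v\in V(G)$, let $R_v$ be the reach set of $v$ in $\{u: u\le v\}$. Thus $\partial R_v$ consists of the later vertices that $v$ reaches through earlier ones. The \emph{width} of the order is $\max_v|\partial R_v|$, and the \emph{Kelly-width} $\kw(G)$ is one more than the least width of an order. For the reverse order, all vertices of $\{v\}\cup\partial R_v$ are weakly reachable from $v$ in the sense of~\cite{KORS}, so Kelly-width is at most directed tree-depth.

The game against the \emph{inert} robber differs from the one above in two ways. The cops do not see the robber, and he may move only in rounds in which his vertex belongs to $C'$. A strategy is monotone if the set of vertices on which the robber might be never gains a vertex.

\begin{theorem}[\cite{HK}]\label{thm:HK}
The Kelly-width $\kw(G)$ is the least number of cops that have a monotone winning strategy against the inert robber on $G$.
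\end{theorem}

\section{Monotone strategies}

Clearly $\cop(G)\le\dw(G)$. This section is devoted to the converse.

\begin{theorem}\label{thm:main}
If $\cop(G)\le k$, then $\dw(G)\le 23\cdot3^{k+1}(k+1)^2$.
\end{theorem}

We fix $k$ and put $b=(k+1)^2$. In Section~\ref{sec:tame} we turn a winning strategy into a nested family of sets with small boundaries. In Section~\ref{sec:build} we turn such a family into a monotone strategy.

\subsection{Nested separations}\label{sec:tame}

The induction will pass to subgraphs in which sets are measured by a function other than the size of the boundary, and in which the cops only have to drive the robber into one of certain target sets. The next definition collects these data.

\begin{definition}
Let $0\le j\le k+1$. A \emph{frame of height $j$} is a triple $(H,f,\LL)$, where $H$ is a digraph and the following hold.
\begin{itemize}
\item[(F1)] $f$ is a submodular function on the subsets of $V(H)$ with non-negative integer values, $f(\emptyset)=0$, and $f(S)\ge1$ whenever $\emptyset\neq S\neq V(H)$.
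\item[(F2)] $|\partial_HS|\le f(S)+(k+1)(k+1-j)$ for all $S\subseteq V(H)$.
\item[(F3)] $\LL$ is a family of subsets of $V(H)$ with $\emptyset\in\LL$ and $|\partial_HL|\le b$ for all $L\in\LL$.
\end{itemize}
A set is \emph{final} if it is contained in a member of $\LL$. We define \emph{tame} sets by recursion on their size. A set $T$ is tame if it is final, or if $f(T)\le j$ and there is a set $X\subseteq T$ with $|X|\le 2b$ such that every reach set of $T\setminus X$ is contained in a tame proper subset of $T$. Such a set $X$ is called a \emph{splitter} of $T$.
\end{definition}

By (F2), every set $S$ with $f(S)\le j$ satisfies $|\partial S|\le b$. The following lemma transfers tameness to subsets and to other frames.

\begin{lemma}\label{lem:trace}
Let $(H,f,\LL)$ and $(H',f',\LL')$ be frames of heights $j$ and $j'$, where $H'$ is an induced subgraph of $H$. Let $T\subseteq V(H)$ and $U\subseteq V(H')$. Suppose that for every tame set $S\subseteq T$ of the first frame, either $S\cap U$ is final in the second frame, or $S$ is not final and $f'(S\cap U)\le j'$. Then $S\cap U$ is tame in the second frame for every such $S$.
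\end{lemma}
\begin{proof}
We use induction on $|S|$. We may assume that $S\cap U$ is not final. Then $S$ has a splitter $X$, and $f'(S\cap U)\le j'$. If some tame $S'\subsetneq S$ satisfies $S'\cap U=S\cap U$, we are done by induction, so assume that there is none. Every reach set of $(S\cap U)\setminus X$ lies in a reach set of $S\setminus X$, and hence in $S'\cap U$ for some tame $S'\subsetneq S$. The set $S'\cap U$ is tame by induction and is a proper subset of $S\cap U$. So $X\cap U$ is a splitter of $S\cap U$.
\end{proof}

For a digraph $G$, let $f_G(\emptyset)=0$ and $f_G(S)=|\partial S|+1$ for $S\neq\emptyset$. This function is submodular, and $(G,f_G,\{\emptyset\})$ is a frame of height $k+1$. Its tame sets have boundaries of size at most $k$.

\begin{lemma}\label{lem:uncross}
If $\cop(G)\le k$, then $V(G)$ is tame in the frame $(G,f_G,\{\emptyset\})$ of height $k+1$.
\end{lemma}
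\begin{proof}
Call a pair $(T,X)$ with $X\subseteq T$ \emph{covered} if every reach set of $T\setminus X$ is contained in a tame set, not necessarily a subset of $T$.

\begin{claim}\label{cl:covered}
If $(T,X)$ is covered, $|\partial T|\le k$ and $|X|\le k$, then $T$ is contained in a tame set.
\end{claim}

Suppose that a tame set $S$ satisfies $|\partial(T\cup S)|<|\partial T|$. Then we replace $T$ by $T'=T\cup S$ and $X$ by $X'=(X\cup\partial T\cup\partial S)\cap T'$. The new pair is covered. Indeed, a reach set of $T'\setminus X'$ that starts in $S$ stays in $S$, and one that starts in $T$ stays in $T\setminus X$. Each replacement decreases $|\partial T|$ and adds at most $2k$ vertices to $X$. After at most $k$ replacements we therefore have $|X|\le k+2k^2\le2b$ and $|\partial(T\cup S)|\ge|\partial T|$ for all tame $S$.

Submodularity now gives $|\partial(S\cap T)|\le|\partial S|\le k$ for all tame $S$. By Lemma~\ref{lem:trace}, applied with both frames equal and with $U=T$, all these sets $S\cap T$ are tame. If one of them equals $T$, then $T$ is tame. Otherwise every reach set of $T\setminus X$ lies in a tame proper subset of $T$, and again $T$ is tame. This proves the claim.

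\medskip
We show by induction on $t$ that if $k$ cops can win from $(C,u)$ within $t$ rounds, then the reach set $R$ of $u$ in $V(G)\setminus C$ is contained in a tame set. Let $C'$ be the first announcement of such a strategy. The robber can move to any $u'\in R\setminus C'$, so the cops win from $(C',u')$ within $t-1$ rounds; if $t=1$, there is no such $u'$. The reach set of $u'$ in $R\setminus C'$ lies in its reach set in $V(G)\setminus C'$, and hence in a tame set. Thus $(R,R\cap C')$ is covered. Since $\partial R\subseteq C$, Claim~\ref{cl:covered} applies.

The game has finitely many positions, so the cops win from every position $(\emptyset,u)$ within a bounded number of rounds. Hence $(V(G),\emptyset)$ is covered, and Claim~\ref{cl:covered} shows that $V(G)$ is tame.
\end{proof}

\subsection{Building the strategy}\label{sec:build}

Define $g(0)=2b$ and $g(j)=3g(j-1)+(9j+27)b$ for $j\ge1$. By induction we have $g(j)+(\frac92j+\frac{81}4)b=\frac{89}4\cdot3^jb$, and so $g(j)\le23\cdot3^jb$.

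\begin{lemma}\label{lem:main}
Let $(H,f,\LL)$ be a frame of height $j$ in which $V(H)$ is tame. Then in the territory game on $H$ the cops can force a final territory at cost $g(j)$.
\end{lemma}

Theorem~\ref{thm:main} follows at once from Lemmas~\ref{lem:uncross}, \ref{lem:main} and~\ref{lem:territory}. We prove Lemma~\ref{lem:main} by induction on $j$. If $j=0$, then by (F1) every tame proper subset of $V(H)$ is final. So either $V(H)$ is final, or the cops succeed by playing a splitter of $V(H)$.

For the rest of the section, fix a frame $(H,f,\LL)$ of height $j\ge1$, assume that Lemma~\ref{lem:main} holds for height $j-1$, and write $g=g(j-1)$. The cops will keep the territory $R$ inside a tame set $T$. Their difficulty is the set $\partial R\cap T$, which grows when they play splitters. We show how to cut off half of it.

Fix a tame set $T$ that is not final, and a set $P\subseteq V(H)$. Call a set $U$ \emph{heavy} if $|U\cap P|>|P|/2$, and \emph{light} otherwise. Supersets of heavy sets are heavy, and any two heavy sets intersect. For a heavy set $S$, put
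\[\rho(S)=\min\{f(U): U\subseteq S\text{ is heavy}\}.\]

We define a chain $T=B_0\supsetneq B_1\supsetneq\dots\supsetneq B_m$. If $B_i$ has a heavy proper subset $U$ with $f(U)\le f(B_i)$, we consider the heavy proper subsets of $B_i$ that minimize $f$, and let $B_{i+1}$ be an inclusion-wise maximal one. Otherwise we stop and put $m=i$. By construction,
\begin{align}
&f(B_{i+1})\le f(B_i)\le j,\quad\text{and}\quad f(U)>f(B_{i+1})\text{ whenever }B_{i+1}\subsetneq U\subsetneq B_i,\label{eq:chain}\\
&f(U)>f(B_m)\text{ for every heavy }U\subsetneq B_m.\label{eq:last}
\end{align}
In particular $|\partial B_i|\le b$ for all $i$. Let $\LL^*$ consist of the members of $\LL$ and of the light proper subsets of $T$ that are tame and not final. Every $L\in\LL^*$ satisfies $|\partial L|\le b$.

The next lemma is the place where the height drops.

\begin{lemma}\label{lem:layer}
All sets $B_i$ are tame. Moreover, for $i<m$, in the territory game on $H_i=H[B_i\setminus B_{i+1}]$ the cops can force at cost $g$ a territory that is contained in a member of $\LL^*$.
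\end{lemma}
\begin{proof}
Assume that $B_i$ is tame, and write $B=B_{i+1}$. If $S\subseteq B_i$ is tame and not final, then by submodularity and~\eqref{eq:chain},
\[f(S\cap B)\le f(S)+f(B)-f(S\cup B)\le j.\]
Lemma~\ref{lem:trace}, applied with both frames equal and with $U=B$, shows that $B=B_i\cap B$ is tame.

For $S\subseteq V(H_i)$ put $f'(S)=f(S\cup B)-f(B)$, and let $\LL'=\{L\cap V(H_i):L\in\LL^*\}$. We check that $(H_i,f',\LL')$ is a frame of height $j-1$. Condition (F1) follows from~\eqref{eq:chain} and the submodularity of $f$. For (F2), note that $\partial_{H_i}S\subseteq\partial_H(S\cup B)$ and $f(B)\le k+1$. Hence
\[|\partial_{H_i}S|\le f'(S)+f(B)+(k+1)(k+1-j)\le f'(S)+(k+1)(k+2-j).\]
Condition (F3) holds because $\partial_{H_i}(L\cap V(H_i))\subseteq\partial_HL$.

Now let $S\subseteq B_i$ be tame. If $S$ is final, then $S\cap V(H_i)$ is final in the new frame. If $S$ is not final and is disjoint from the heavy set $B$, then $S\in\LL^*$, and the same conclusion holds. In the remaining case $S\cap B$ is a non-empty proper subset of $V(H)$, so (F1) gives
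\[f'(S\cap V(H_i))=f(S\cup B)-f(B)\le f(S)-f(S\cap B)\le j-1.\]
By Lemma~\ref{lem:trace}, the set $V(H_i)=B_i\cap V(H_i)$ is tame in the new frame. The induction hypothesis yields the strategy.
\end{proof}

We now sweep the chain from $B_0$ down to $B_m$.

\begin{lemma}\label{lem:stage}
Suppose that the territory $R$ is contained in $T$, and let $D=\partial R\cap T$. At cost $|D|+g+11b$, the cops can force either a final territory, or a territory $R'$ contained in a set $T'\subsetneq T$ that is tame and not final, such that $D'=\partial R'\cap T'$ satisfies one of the following.
\begin{enumerate}
\item[(a)] $T'$ is light and $|D'\setminus D|\le g+8b$.
\item[(b)] $T'$ is heavy, $\rho(T')>\rho(T)$ and $|D'\setminus D|\le3b$.
\end{enumerate}
\end{lemma}
\begin{proof}
The set $D$ stays fixed during the proof, while $R$ denotes the current territory and $u$ the vertex last chosen by the robber. The cops stop as soon as $R$ is final. For $0\le a\le m$ and $L\in\LL^*$, we say that the play is at \emph{checkpoint $(a,L)$} if
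\begin{itemize}
\item[(C1)] $R\subseteq L\cup B_a$ and $R\cap\partial B_a=\emptyset$,
\item[(C2)] $\partial R\cap B_a\subseteq D$, and
\item[(C3)] $|\partial R\setminus D|\le g+7b$.
\end{itemize}
By (T2), the play starts at checkpoint $(0,\emptyset)$. We show that from checkpoint $(a,L)$ the cops can reach either a checkpoint with a larger first entry or one of the outcomes in the statement.

Let $W$ be the boundary of the territory at the checkpoint. For $a\le i\le m$ put $Z_i=\partial(L\cup B_i)$, so that $|Z_i|\le2b$. For $i=a,a+1,\dots$ the cops try to maintain
\begin{equation}\label{eq:sweep}
R\subseteq L\cup B_i\qquad\text{and}\qquad\partial R\subseteq W\cup Z_i,
\end{equation}
which holds for $i=a$. If~\eqref{eq:sweep} holds for some $i<m$, they play $Z_{i+1}$. This costs at most $|W|+4b\le|D|+g+11b$. Suppose that the robber chooses $u\in L\cup B_{i+1}$. Then $R\subseteq L\cup B_{i+1}$ by (T3). As $Z_i$ is disjoint from $L\cup B_{i+1}$, (T1) and (T2) show that~\eqref{eq:sweep} holds for $i+1$. It remains to say what the cops do if the robber chooses another vertex, and what they do once $i=m$.

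\begin{claim}\label{cl:escape}
If the robber answers $Z_{i+1}$ with a vertex outside $L\cup B_{i+1}$, then the cops can reach a checkpoint with first entry $i+1$ at cost $|D|+g+7b$.
\end{claim}

By~\eqref{eq:sweep} we have $u\in B_i\subseteq B_a$, so $R\subseteq B_a$ by (C1) and (T3). Since $W\cap B_a\subseteq D$, (T1) and (T2) give
\[\partial R\subseteq D\cup\partial B_a\cup Z_i\cup Z_{i+1}.\]
The cops now play $\partial B_i\cup\partial B_{i+1}$, at cost at most $|D|+7b$. The sets $\partial B_a$, $Z_i$, $Z_{i+1}$, $\partial B_i$ and $\partial B_{i+1}$ are all disjoint from $B_{i+1}$. So after this move
\begin{equation}\label{eq:clean}
|\partial R\setminus D|\le7b,\qquad\partial R\cap B_{i+1}\subseteq D,\qquad R\cap\partial B_{i+1}=\emptyset.
\end{equation}
If now $u\in L\cup B_{i+1}$, then $R\subseteq L\cup B_{i+1}$ by (T3), because $Z_{i+1}$ has been played. In this case the play is at checkpoint $(i+1,L)$.

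Otherwise $u\in B_i\setminus B_{i+1}$, and $R\subseteq B_i$ by (T3). Let $W_1$ be the present boundary of $R$. The cops start an imaginary play on $H_i$, with territory $Q=V(H_i)$, in which they follow the strategy of Lemma~\ref{lem:layer}. They copy its moves to the real play, and they copy the robber's answers back for as long as these lie in $V(H_i)$. During this time,
\begin{equation}\label{eq:sim}
R\setminus B_{i+1}\subseteq Q\qquad\text{and}\qquad\partial R\subseteq W_1\cup\partial_{H_i}Q.
\end{equation}
The first inclusion holds initially, and it makes the copied answers legal. It is preserved because $R\cap\partial B_{i+1}=\emptyset$, so that a path inside $R$ cannot leave $B_{i+1}$ after entering it. For the second inclusion, let $w\in\partial R\setminus W_1$. By (T1), the vertex $w$ was played during the imaginary play, at a time when it belonged to the real territory. Hence $w\in V(H_i)\setminus Q$ and $w\notin\partial B_{i+1}$. An in-neighbor of $w$ in $R$ therefore lies outside $B_{i+1}$, and thus in $Q$. This gives $w\in\partial_{H_i}Q$.

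By~\eqref{eq:clean} and~\eqref{eq:sim}, every real move costs at most $|D|+7b+g$. The sets played avoid $B_{i+1}$, so the last two statements of~\eqref{eq:clean} remain true. If the robber ever chooses a vertex of $B_{i+1}$, then $R\subseteq B_{i+1}$ and $\partial R\subseteq D\cup\partial B_{i+1}$, and the play is at checkpoint $(i+1,\emptyset)$. If he does not, the imaginary play ends with $Q\subseteq L'$ for some $L'\in\LL^*$ and with $|\partial_{H_i}Q|\le g$. By~\eqref{eq:sim}, the play is then at checkpoint $(i+1,L')$. This proves the claim.

\medskip
Finally, suppose that~\eqref{eq:sweep} holds for $i=m$. The cops play $\partial L\cup\partial B_m$, at cost at most $|W|+4b\le|D|+g+11b$. The robber has to choose a vertex of $L\cup B_m$.

If $u\in L$, then $R\subseteq L$ by (T3). For $L\in\LL$ the territory is final. Otherwise $T'=L$ is a light proper subset of $T$ that is tame and not final. We have $\partial R\cap L\subseteq W\cup\partial B_m$, so (a) holds by (C3).

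If $u\in B_m$, then $R\subseteq B_m$ by (T3), and $\partial R\cap B_m\subseteq D\cup\partial L$ by (C2). We may assume that $B_m$ is not final. By Lemma~\ref{lem:layer} it has a splitter $X$. The cops play $X$, at cost at most $|D|+4b$. The new territory lies in a reach set of $B_m\setminus X$, and hence in a tame set $T'\subsetneq B_m$, which we may assume is not final. Now $D'\subseteq D\cup\partial L\cup X$, so $|D'\setminus D|\le3b$. If $T'$ is light, then (a) holds. If $T'$ is heavy, then so are $B_m$ and $T$. By~\eqref{eq:last} we get $\rho(T')>f(B_m)\ge\rho(T)$, and (b) holds.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:main} for $j\ge1$]
We may assume that $V(H)$ is not final. The cops start with $T=V(H)$ and $D=\emptyset$, and they proceed in phases. At the beginning of a phase they fix $P=D$. With this set $P$ they apply Lemma~\ref{lem:stage} repeatedly, replacing $(T,D)$ by $(T',D')$ each time. The phase ends when outcome (a) occurs. Every application makes $T$ smaller, so the territory eventually becomes final. We only have to bound the cost.

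A heavy set $T$ that is tame and not final satisfies $0\le\rho(T)\le f(T)\le j$. Hence outcome (b) occurs at most $j$ times in a phase. Put $c=g+(3j+8)b$. At the end of a phase, $D$ has at most $3jb+g+8b=c$ elements outside $P$. It has at most $|P|/2$ elements in $P$, because it is contained in a light set. By induction, every phase therefore begins with $|P|\le2c$. It follows that $|D|\le2c+3jb$ whenever Lemma~\ref{lem:stage} is applied. Every move thus costs at most
\[2c+3jb+g+11b=3g+(9j+27)b=g(j).\qedhere\]
\end{proof}

This completes the proof of Theorem~\ref{thm:main}.

\section{Kelly-width}

Theorem~\ref{thm:main} arranges the separators of a strategy consistently along each play. We now show that they cannot always be arranged into one linear order.

\begin{theorem}\label{thm:kelly}
For every integer $K\ge1$ there is a digraph $G$ with $\dw(G)\le10$ and $\kw(G)\ge K+2$.
\end{theorem}

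\subsection{Separating Kelly-width from DAG-width}

Fix $K$. Take a rooted tree in which every internal node has $K+1$ children and every leaf has depth $K+1$. Let $N$ be the digraph whose vertices are the nodes of this tree, together with a new vertex $p^\circ$ for every internal node $p$. Its arcs are $(w,p)$ and $(w,p^\circ)$ for every internal node $p$ and every child $w$ of $p$. Note that $N$ is acyclic.

We define digraphs $G_0,G_1,\dots$, each with a set of distinguished vertices called \emph{exits}. The digraph $G_0$ is a single vertex, which is an exit. To obtain $G_{n+1}$, take a copy of $N$, a new vertex $x$, and $K+1$ disjoint copies of $G_n$ for every ordered pair $(p,q)$ of internal nodes of $N$. Then add the following arcs:
\begin{itemize}
\item from $x$ to every vertex of every copy of $G_n$;
\item from every exit of a copy belonging to $(p,q)$ to all children of $p$ and all children of $q$;
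\item from every vertex $p^\circ$ of $N$ to $x$.
\end{itemize}
The exits of $G_{n+1}$ are the vertices $p^\circ$ of this copy of $N$. We prove Theorem~\ref{thm:kelly} for $G=G_{K+1}$.

\begin{lemma}\label{lem:order}
Let a digraph containing $G_n$ as a subgraph be given, together with an order of width at most $K$. Then there is a vertex $v$ of $G_n$ such that $R_v$ contains an exit of $G_n$ and $|\partial R_v\cap V(G_n)|\ge n$.
\end{lemma}
\begin{proof}
The case $n=0$ is trivial. Assume the statement for $n$, and consider $G_{n+1}$. At most $K$ out-neighbors of $x$ come after $x$. So for every pair $(p,q)$, one of its $K+1$ copies of $G_n$ lies entirely before $x$. Let $v_{pq}<x$ be the vertex that the induction hypothesis provides for this copy. If $R_{v_{pq}}$ contains an exit of $G_{n+1}$, then $x\in\partial R_{v_{pq}}$, and $v_{pq}$ is as required. Suppose for a contradiction that this happens for no pair.

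For an internal node $p$, let $e(p)$ be its earliest child in the order. The set $R_{v_{pq}}$ contains an exit of the chosen copy, and this exit has arcs to all children of $p$ and of $q$. Hence each of these children lies in $R_{v_{pq}}$ if it comes before $v_{pq}$, and in $\partial R_{v_{pq}}$ otherwise. As $q$ has $K+1$ children, we obtain $e(q)<v_{pq}$ for every pair $(p,q)$.

Choose $q$ so that $e(q)$ is as late as possible. Let $p_0$ be the root, and let $p_{i+1}=e(p_i)$ for $0\le i\le K$. Put $v=v_{p_Kq}$. Then $p_i\le e(q)<v$ for $1\le i\le K+1$. The node $p_{K+1}$ is a child of $p_K$, so it lies in $R_v$. Following the arcs towards the root, we see that $p_K,\dots,p_1$ lie in $R_v$ as well. The vertices $p_0^\circ,\dots,p_K^\circ$ are out-neighbors of $p_1,\dots,p_{K+1}$, and by assumption none of them lies in $R_v$. Hence $|\partial R_v|\ge K+1$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:ten}
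In the territory game on $G_{K+1}$, the cops can force the empty territory at cost $10$.
\end{lemma}
\begin{proof}
Suppose first that the territory $R$ induces an acyclic digraph and is the reach set of the robber's vertex $u$. Then $u$ has no in-neighbor in $R$, so playing $\{u\}$ shrinks the territory without adding a vertex to its boundary. By repeating this, the cops win at cost $|\partial R|+1$.

Let $F$ be one of the copies of some $G_n$ that occur, at any depth, in the construction of $G_{K+1}$. If $F$ belongs to the pair $(p,q)$, let $Y_F$ be the set of children of $p$ and $q$, and let $Z_F=\{p,p^\circ,q,q^\circ\}$. For $F=G_{K+1}$ let $Y_F=Z_F=\emptyset$. In both cases $\partial(V(F)\cup Y_F)\subseteq Z_F$. We show by induction on $n$ that the cops win at cost $10$ from every territory $R\subseteq V(F)\cup Y_F$ with $\partial R\subseteq Z_F$ that arises in a play. For $n=0$ the territory is acyclic, and the first paragraph applies.

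For $n\ge1$, let $x$ and $N$ be the top-level parts of $F$. The cops play $\{x\}$. The set $V(N)\cup Y_F$ induces an acyclic digraph, and its boundary lies in $Z_F\cup\{x\}$. So if the robber chooses a vertex of this set, the territory stays inside it and the cops win at cost $6$. Otherwise he chooses a vertex in a copy $F'$ of $G_{n-1}$, and the territory lies in $V(F')\cup V(N)\cup Y_F$. The cops then play $Z_{F'}$, at cost at most $9$.

If the robber now chooses a vertex of $V(F')\cup Y_{F'}$, then the territory lies in this set by (T3). Its boundary lies in $Z_{F'}$ by (T1) and (T2), and the induction hypothesis applies. Otherwise the territory lies in $V(N)\cup Y_F$ and its boundary has at most $9$ vertices, so the cops win at cost $10$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:kelly}]
By Lemma~\ref{lem:order} with $n=K+1$, the digraph $G_{K+1}$ has no order of width at most $K$. Hence $\kw(G_{K+1})\ge K+2$. By Lemmas~\ref{lem:ten} and~\ref{lem:territory}, $\dw(G_{K+1})\le10$.
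\end{proof}

\subsection{The inert robber}

Hunter and Kreutzer~\cite{HK} observed that monotone strategies against the visible robber give strategies, in general not monotone, against the inert robber. We include the argument in our notation.

\begin{lemma}\label{lem:inert}
If the cops can force the empty territory on $G$ at cost $g$, then $g$ cops can catch the inert robber on $G$.
\end{lemma}
\begin{proof}
For every position of the given strategy, with territory $R$ and next move $X$, we define a routine. The cops first move to $\partial R$ and then to $\partial R\cup(X\cap R)$. After that they run, one after another, the routines for all territories $R'$ that the robber could choose in answer to $X$. The routine places cops only on $R\cup\partial R$, so it does not disturb a robber outside this set.

We claim that it catches a robber who starts in $R$. He is not disturbed by the move to $\partial R$. After the second move he is either caught or on a vertex $u\in R\setminus X$. By (T1), this vertex lies in none of the sets $\partial R'$. He therefore stays on $u$ until the first routine with $u\in R'$ is run. There is such a routine, and by induction it catches him. The routine for $R=V(G)$ is the required strategy.
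\end{proof}

Combining Lemmas~\ref{lem:ten} and~\ref{lem:inert} with Theorems~\ref{thm:HK} and~\ref{thm:kelly}, we find that Theorem~\ref{thm:main} has no analogue for the inert robber.

\begin{corollary}
For every $K$ there is a digraph on which $10$ cops can catch the inert robber, while every monotone winning strategy needs more than $K$ cops.
\end{corollary}

\end{document}
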